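\documentclass[11pt]{article}
\usepackage[a4paper,width=147mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\til}{\widetilde}
\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}

\title{On conjectures of Friedl and Wise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

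\begin{abstract}
We show that a $2$-complex with vanishing second $L^2$-Betti number has locally indicable fundamental group. The proof follows twisted $L^2$-homology along a tower of infinite cyclic covers. As a consequence, we prove Friedl's conjecture that the Bieri--Neumann--Strebel invariant of every group of deficiency one is determined by an integral polytope. Wise conjectured that the fundamental groups of the same $2$-complexes are coherent. We prove the homological version of his conjecture in general, and the conjecture itself for compact nonpositively curved complexes and for hyperbolic groups.
\end{abstract}

\section{Introduction}

By Thurston's theorem on fibered faces, the Bieri--Neumann--Strebel (BNS) invariant $\Sigma(G)$ of a $3$-manifold group is described by a polytope. Friedl conjectured that the same is true for all groups of deficiency one.

\begin{conj}[{Friedl, see~\cite{kielak}}]\label{conj:friedl}
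Let $G$ be a group presented by $n$ generators and $n-1$ relations. Then there is an integral polytope $P\subset H_1(G;\RR)$, with some of its vertices marked, such that a nonzero character $\phi\colon G\to\RR$ lies in $\Sigma(G)$ if and only if $\phi$ attains its minimum on $P$ exactly at a marked vertex.
\end{conj}

Kielak~\cite{kielak} proved this under the assumption that $\ZZ G$ embeds in a skew field. A hypothesis of the same kind, the Atiyah conjecture, underlies the recent work of Chen~\cite{chen} and of Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta~\cite{jzksp}. They show that the \emph{twisted} $L^2$-Betti numbers, which measure the $L^2$-homology of infinite cyclic covers, are polyhedral seminorms.

The lack of a skew field is also an obstacle in a second problem. Recall that a group is \emph{coherent} if its finitely generated subgroups are finitely presented.

\begin{conj}[{Wise, see~\cite{wise-invitation,kkw}}]\label{conj:wise}
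Let $X$ be a $2$-complex with $b_2^{(2)}(\til X)=0$. Then $\pi_1(X)$ is coherent.
\end{conj}

Fisher~\cite{fisher} proved this for finitely generated RFRS groups. Jaikin-Zapirain and Linton~\cite{jzl} showed that the finitely generated subgroups of $\pi_1(X)$ are of type $\FP_2$, provided that $\pi_1(X)$ is \emph{locally indicable}, meaning that each of its nontrivial finitely generated subgroups surjects onto $\ZZ$.

Our main theorem says that these additional hypotheses are automatic, with the exception of RFRS.

\begin{thm}\label{thm:main}
Let $X$ be a $2$-complex with $b_2^{(2)}(\til X)=0$. Then $\pi_1(X)$ is locally indicable. In particular, it satisfies the Atiyah conjecture and its integral group ring embeds in a skew field.
\end{thm}

No residual property or finiteness condition is assumed. Together with Kielak's work, this settles the first conjecture, and it also identifies the groups for which that conjecture is not vacuous.

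\begin{thm}\label{thm:friedl}
Conjecture~\ref{conj:friedl} holds. Moreover, a group of deficiency one with nonempty BNS invariant is an ascending HNN extension of a finitely generated free group.
\end{thm}

The second assertion extends a theorem of Kochloukova~\cite{kochloukova}, which treats the case of a finitely generated kernel; see also Bieri~\cite{bieri}. For the second conjecture we obtain the following.

\begin{thm}\label{thm:wise}
Let $X$ be a $2$-complex with $b_2^{(2)}(\til X)=0$. Then every finitely generated subgroup of $\pi_1(X)$ is of type $\FP$. If $X$ is compact and nonpositively curved, or if $\pi_1(X)$ is word-hyperbolic, then $\pi_1(X)$ is coherent.
\end{thm}

We do not prove Conjecture~\ref{conj:wise} for arbitrary $2$-complexes; Remark~\ref{rem:gap} explains what is missing. The nonpositively curved case rests on a statement of independent interest: every subgroup of type $\FP_2$ in the fundamental group of a compact nonpositively curved $2$-complex is finitely presented (Proposition~\ref{prop:fp2}). It also proves, for such complexes, Wise's conjecture that nonpositive immersions imply coherence (Corollary~\ref{cor:npi}).

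Our argument uses twisted $L^2$-homology, as does~\cite{chen}. There, the $L^2$-homology of an infinite cyclic cover is treated as a module over a Laurent polynomial ring, and is then compared with the $L^2$-homology of a compact piece of that cover. We make a similar comparison, with two differences. We keep the von Neumann algebra as the coefficient ring, since no skew field is available at the outset. We also twist by characters that are defined only on a finite subcomplex, and not on the ambient group. The comparison can then be iterated, with the same coefficients, until no character is left.

\subsection{Acknowledgments}
Several classical ideas enter the proofs. Proposition~\ref{prop:twisted} is Adams's argument for infinite cyclic covers~\cite{adams}, with local coefficients. The towers of Lemma~\ref{lemma:tower} are those of Howie~\cite{howie}, and Wise~\cite{wise-npi} used towers to deduce local indicability from nonpositive immersions. Proposition~\ref{prop:fp} follows Jaikin-Zapirain--Linton~\cite{jzl}, and the completion in Proposition~\ref{prop:free} is of the Novikov type used in~\cite{kochloukova,bieri,fisher}. Section~\ref{sec:coherence} uses the Morse theory of Bestvina--Brady~\cite{bb} and the description of $\FP_2$ groups by perfect kernels due to Bieri--Strebel~\cite{bs}.

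\subsection{AI Declaration}
This paper, including its proofs, was written by an AI model.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the facts we need on $L^2$-homology, its twisted version, and BNS invariants. Theorem~\ref{thm:main} is proved in Section~\ref{sec:towers} and Theorem~\ref{thm:friedl} in Section~\ref{sec:deficiency}. Section~\ref{sec:coherence} deals with nonpositive curvature and completes the proof of Theorem~\ref{thm:wise}.

\section{Preliminaries}\label{sec:prelim}

Groups are countable, and a \emph{$2$-complex} is a countable connected CW complex of dimension at most $2$. Coefficient modules are right modules. Given a map $K'\to K$, local coefficients on $K$ are pulled back to $K'$ without change of notation.

\subsection{\texorpdfstring{$L^2$}{L2}-homology of \texorpdfstring{$2$}{2}-complexes}

Let $K$ be a $2$-complex and let $V$ be a $\ZZ\pi_1(K)$-module. The chain group $C_i(K;V)$ is a direct sum of copies of $V$, one for each $i$-cell. As there are no $3$-cells, $H_2(K;V)$ is the group of $2$-cycles. Hence
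\begin{equation}\label{eq:monotone}
H_2(K';V')\subseteq H_2(K;V)
\end{equation}
for every connected subcomplex $K'\subseteq K$ and every submodule $V'\subseteq V$.

Let $\NN G$ be the von Neumann algebra of a group $G$, with L\"uck's additive dimension function $\dim_{\NN G}$~\cite[Chapter~6]{luck}. Given a homomorphism $\mu\colon\pi_1(K)\to G$, we write
\[
b_i^{(2)}(K;\mu)=\dim_{\NN G}H_i(K;\NN G).
\]
When $\mu$ is the identity, this is the usual $L^2$-Betti number $b_i^{(2)}(\til K)$.

\begin{lemma}\label{lemma:basic}
Let $K$ be a $2$-complex and let $\mu\colon\pi_1(K)\to G$ be a homomorphism.
\begin{enumerate}[label=(\arabic*)]
\item We have $b_2^{(2)}(K;\mu)=0$ if and only if $H_2(K;\NN G)=0$.
\item If this holds and $K$ is finite, then $\chi(K)\le 1/|\im\mu|$, where $1/\infty=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $H_2(K;\NN G)$ is contained in a free module. Since $\NN G$ is semihereditary, its finitely generated submodules are projective, and nonzero finitely generated projective modules have positive dimension~\cite[Theorem~6.7 and Lemma~6.28]{luck}. This proves~(1).

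For~(2), additivity of the dimension gives $\chi(K)=b_0^{(2)}(K;\mu)-b_1^{(2)}(K;\mu)$. We conclude because $b_0^{(2)}(K;\mu)=1/|\im\mu|$ by~\cite[Theorem~6.54]{luck}.
\end{proof}

\begin{lemma}\label{lemma:covers}
Let $X$ be a $2$-complex with $b_2^{(2)}(\til X)=0$. Then $X$ is aspherical, and every connected cover $Y$ of $X$ satisfies $b_2^{(2)}(\til Y)=0$.
\end{lemma}
\begin{proof}
Let $G=\pi_1(X)$ and $H=\pi_1(Y)$. Both $\ZZ G$ and $\NN H\otimes_{\ZZ H}\ZZ G$ are $\ZZ G$-submodules of $\NN G$. For the latter, note that the subspaces $\NN H\cdot g\subseteq\ell^2(Hg)$ are orthogonal for distinct cosets $Hg$. By~\eqref{eq:monotone} and Shapiro's lemma, $H_2(\til X;\ZZ)=0$ and $H_2(Y;\NN H)=0$. The first equality shows that $\til X$ is contractible.
\end{proof}

Let $\mathcal U G$ be the algebra of operators affiliated to $\NN G$, and let $\DD(G)$ be the division closure of $\mathbb C G$ in $\mathcal U G$.

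\begin{thm}[{Jaikin-Zapirain--L\'opez-\'Alvarez~\cite{jzla}}]\label{thm:atiyah}
A locally indicable group $G$ satisfies the strong Atiyah conjecture over $\mathbb C$. Equivalently, $\DD(G)$ is a skew field.
\end{thm}

The algebra $\mathcal U G$ is an Ore localization of $\NN G$, and hence is flat over it~\cite[Theorem~8.22]{luck}. Combined with~\eqref{eq:monotone}, this shows that $H_2(K;\NN G)=0$ implies $H_2(K;\DD(G))=0$.

\subsection{Twisted homology}

Let $\phi\colon\pi_1(K)\surj\ZZ$ be an epimorphism, and let $K_\phi\to K$ be the associated infinite cyclic cover.

\begin{defin}
Given a $\ZZ\pi_1(K)$-module $V$, let $V[u^\pm]$ be the module of Laurent polynomials with coefficients in $V$, with action
\[
(vu^k)\cdot g=(vg)\,u^{k+\phi(g)}.
\]
The \emph{twisted homology} of $K$ is $H_*(K;V[u^\pm])$.
\end{defin}

The map $v\otimes g\mapsto(vg)u^{\phi(g)}$ identifies $V\otimes_{\ZZ\ker\phi}\ZZ\pi_1(K)$ with $V[u^\pm]$. Thus Shapiro's lemma gives
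\begin{equation}\label{eq:shapiro}
H_*(K;V[u^\pm])\simeq H_*(K_\phi;V).
\end{equation}
For $V=\NN G$, the dimensions of these modules are the twisted $L^2$-Betti numbers of~\cite{fl,chen}, taken with respect to $(\mu,\phi)\colon\pi_1(K)\to G\times\ZZ$ and the projection onto $\ZZ$. We stress that $\phi$ is not required to factor through $\mu$.

\subsection{BNS invariants}

Let $G$ be finitely generated. The \emph{BNS invariant} $\Sigma(G)$ is the set of nonzero characters $\phi\colon G\to\RR$ such that the subgraph of a Cayley graph spanned by $\{g\mid\phi(g)\ge0\}$ is connected. The \emph{ascending HNN extension} defined by a group $B$, called the \emph{base}, and an injective endomorphism $\theta$ of $B$ is
\begin{equation}\label{eq:hnn}
\langle B,t\mid t^{-1}bt=\theta(b)\text{ for all }b\in B\rangle.
\end{equation}
Its \emph{associated character} sends $B$ to $0$ and $t$ to $1$.

\begin{prop}[{\cite[Theorem~A and Proposition~4.3]{bns}}]\label{prop:bns}
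The set $\Sigma(G)$ is open in $\Hom(G,\RR)$ and invariant under positive scaling. If it contains an epimorphism $\phi\colon G\surj\ZZ$, then $G$ is an ascending HNN extension with finitely generated base and associated character $\pm\phi$.
\end{prop}

We say that $\Sigma(G)$ is \emph{determined by a marked polytope} if the conclusion of Conjecture~\ref{conj:friedl} holds for $G$. The following theorem comes from Kielak's study of Newton polytopes of determinants over skew fields.

\begin{thm}[{Kielak~\cite[Section~5]{kielak}}]\label{thm:kielak}
Let $G$ be a finitely presented group of deficiency one such that $\ZZ G$ embeds in a skew field. Then $\Sigma(G)$ is determined by a marked polytope.
\end{thm}

\section{Towers of cyclic covers}\label{sec:towers}

We first show that vanishing in the top degree passes from ordinary homology to twisted homology, and from there to compact pieces of the cyclic cover.

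\begin{prop}\label{prop:twisted}
Let $K$ be a $2$-complex and let $V$ be a $\ZZ\pi_1(K)$-module with $H_2(K;V)=0$. Then $H_2(K;V[u^\pm])=0$ for every epimorphism $\phi\colon\pi_1(K)\surj\ZZ$. Consequently, $H_2(K';V)=0$ for every connected subcomplex $K'\subseteq K_\phi$.
\end{prop}
\begin{proof}
A chain $c\in C_2(K;V[u^\pm])$ is a Laurent polynomial in $u$ with coefficients in $C_2(K;V)$. If $c\ne0$, define its \emph{width} as the difference between its largest and smallest exponents. Multiplication by $u-1$ is an injective chain map, and evaluation at $u=1$ is a chain map onto $C_*(K;V)$.

Suppose that there is a nonzero cycle, and choose one, $c$, of minimal width. Then $c(1)$ is a cycle in $C_2(K;V)$, so $c(1)=0$. Hence $c=(u-1)c'$ for a nonzero chain $c'$ of smaller width. From $(u-1)\partial c'=\partial c=0$ we get $\partial c'=0$, contradicting the choice of $c$.

The last assertion follows from~\eqref{eq:shapiro} and~\eqref{eq:monotone}.
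\end{proof}

The next lemma produces the complexes to which Proposition~\ref{prop:twisted} will be applied.

\begin{lemma}\label{lemma:tower}
Let $X$ be a simplicial $2$-complex, let $S$ be a finite connected simplicial complex with $H^1(S;\ZZ)=0$, and let $f\colon S\to X$ be a simplicial map. Then $f$ factors as
\[
S\longrightarrow K_m\longrightarrow K_{m-1}\longrightarrow\cdots\longrightarrow K_0\subseteq X,
\]
where:
\begin{itemize}
\item every $K_i$ is a finite connected simplicial complex;
\item $K_{i+1}$ is a subcomplex of a connected infinite cyclic cover of $K_i$, and $K_{i+1}\to K_i$ is the restriction of the covering map;
\item $H^1(K_m;\ZZ)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $K_0=f(S)$ and $f_0=f$. Suppose that we have constructed a surjective simplicial map $f_i\colon S\to K_i$. If $H^1(K_i;\ZZ)=0$, we stop. Otherwise, choose an epimorphism $\phi\colon\pi_1(K_i)\surj\ZZ$. Its pullback to $S$ is zero, so $f_i$ lifts to a simplicial map $f_{i+1}\colon S\to(K_i)_\phi$. Let $K_{i+1}$ be the image of $f_{i+1}$.

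The projection $K_{i+1}\to K_i$ is surjective. If it were injective on vertices, it would be a simplicial isomorphism. Its inverse would then be a section of the connected cover $(K_i)_\phi\to K_i$, which is impossible. Therefore $K_{i+1}$ has more vertices than $K_i$. No $K_i$ has more vertices than $S$, so the construction stops.
\end{proof}

We can now prove a slightly more general form of the main theorem.

\begin{thm}\label{thm:general}
Let $X$ be a $2$-complex, and let $\mu\colon\pi_1(X)\to G$ be a homomorphism with $b_2^{(2)}(X;\mu)=0$. If $H\le\pi_1(X)$ is finitely generated and has finite abelianization, then $\mu(H)$ is trivial.
\end{thm}
\begin{proof}
Every $2$-complex is homotopy equivalent to a simplicial $2$-complex, so we may assume that $X$ is simplicial.

Let $h_1,\dots,h_n$ generate $H$, and let $N$ be the order of its abelianization. There are words $w_1,\dots,w_n$ in the commutator subgroup of the free group on $x_1,\dots,x_n$ such that $h_j^N=w_j(h_1,\dots,h_n)$. The finitely presented group
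\[
H'=\langle x_1,\dots,x_n\mid x_j^N=w_j\text{ for }j=1,\dots,n\rangle
\]
has finite abelianization and surjects onto $H$. Triangulate its presentation complex and apply simplicial approximation. This gives a finite connected simplicial complex $S$ with $H^1(S;\ZZ)=0$, and a simplicial map $f\colon S\to X$ with $f_*\pi_1(S)=H$, up to conjugacy.

Factor $f$ as in Lemma~\ref{lemma:tower}, and pull back the coefficients $\NN G$ to each $K_i$. We have $H_2(X;\NN G)=0$ by Lemma~\ref{lemma:basic}~(1), and so $H_2(K_0;\NN G)=0$ by~\eqref{eq:monotone}. Applying Proposition~\ref{prop:twisted} $m$ times, we obtain $H_2(K_m;\NN G)=0$.

The image of $\pi_1(K_m)$ in $G$ contains a conjugate of $\mu(H)$, because $f$ factors through $K_m$. Lemma~\ref{lemma:basic}~(2) therefore gives
\begin{equation}\label{eq:upper}
\chi(K_m)\le 1/|\mu(H)|.
\end{equation}
On the other hand, the ordinary first Betti number of $K_m$ is zero, so
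\begin{equation}\label{eq:lower}
\chi(K_m)=1+\dim_{\mathbb Q}H_2(K_m;\mathbb Q)\ge1.
\end{equation}
Comparing~\eqref{eq:upper} and~\eqref{eq:lower}, we conclude that $|\mu(H)|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\mu$ to be the identity in Theorem~\ref{thm:general}. Every nontrivial finitely generated subgroup of $\pi_1(X)$ then has infinite abelianization, and so surjects onto $\ZZ$. The remaining assertions follow from Theorem~\ref{thm:atiyah}.
\end{proof}

In particular, the Atiyah conjecture can be dropped from the hypotheses of the seminorm theorem of~\cite[Corollary~3.2]{chen} and~\cite{jzksp} in dimension two:

\begin{cor}
The twisted $L^2$-Betti numbers of a finite $L^2$-acyclic $2$-complex are polyhedral seminorms.
\end{cor}

\section{Groups of deficiency one}\label{sec:deficiency}

\subsection{Finitely generated subgroups}

With a skew field at hand, the argument of Jaikin-Zapirain and Linton~\cite{jzl} applies. We include it for completeness.

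\begin{prop}\label{prop:fp}
Let $X$ be a $2$-complex with $b_2^{(2)}(\til X)=0$. Then every finitely generated subgroup $H\le\pi_1(X)$ is of type $\FP$.
\end{prop}
\begin{proof}
Let $Z=\til X$ and $Y=H\backslash Z$. By Lemma~\ref{lemma:covers}, $Z$ is contractible and $H_2(Y;\NN H)=0$. By Theorems~\ref{thm:main} and~\ref{thm:atiyah}, $\DD=\DD(H)$ is a skew field, and the boundary map
\[
\partial\colon\DD\otimes_{\ZZ H}C_2(Z)\longrightarrow\DD\otimes_{\ZZ H}C_1(Z)
\]
is injective.

Choose a finite connected subgraph $K\subseteq Y$ such that $\pi_1(K)\to H$ is onto. Its preimage $L\subseteq Z$ is a connected graph. Let $W\subseteq C_2(Z)$ be the module of chains with boundary in $C_1(L)$. Then $W=H_2(Z,L)\simeq H_1(L)$. Since $H_1(Z,L)=H_0(Z,L)=0$, the sequence
\[
0\longrightarrow W\longrightarrow C_2(Z)\longrightarrow C_1(Z,L)\longrightarrow C_0(Z,L)\longrightarrow0
\]
is exact. Its last three nonzero terms are free $\ZZ H$-modules, so $W$ is a direct summand of $C_2(Z)$.

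The $\DD$-span of $W$ is mapped injectively by $\partial$ into the finite-dimensional space $\DD\otimes_{\ZZ H}C_1(L)$. It is therefore contained in the span of finitely many of the $2$-cells of $Y$. As $\ZZ H\subseteq\DD$, the module $W$ lies in the free $\ZZ H$-module on those cells. Being a direct summand of that module, $W$ is finitely generated and projective. Thus
\[
0\longrightarrow H_1(L)\longrightarrow C_1(L)\longrightarrow C_0(L)\longrightarrow\ZZ\longrightarrow0
\]
is a resolution by finitely generated projective $\ZZ H$-modules.
\end{proof}

\subsection{Ascending HNN extensions}

\begin{prop}\label{prop:free}
Let $X$ be a $2$-complex with $b_2^{(2)}(\til X)=0$. If $G=\pi_1(X)$ is an ascending HNN extension with finitely generated base $B$, then $B$ is free.
\end{prop}
\begin{proof}
Write $G$ as in~\eqref{eq:hnn}, with associated character $\phi$. By Proposition~\ref{prop:fp}, $B$ is of type $\FP$. We claim that $H_2(B;M)=0$ for every $\ZZ B$-module $M$.

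The induced module $V=M\otimes_{\ZZ B}\ZZ G$ is graded by $\phi$, say $V=\bigoplus_{k\in\ZZ}V_k$. Each $V_k$ is a $\ZZ B$-submodule, and $V_k\,t=V_{k+1}$. Consider the completion
\[
\widehat V=\bigcup_{j\in\ZZ}\ \prod_{k\ge j}V_k,
\]
which is again a $\ZZ G$-module. Since $X$ is aspherical, Shapiro's lemma and~\eqref{eq:monotone} give
\[
H_2(B;M)\simeq H_2(G;V)\subseteq H_2(G;\widehat V).
\]

The Mayer--Vietoris sequence of the HNN extension~\cite[Section~VII.9]{brown} reads
\[
\cdots\longrightarrow H_i(B;\widehat V)\xrightarrow{\ 1-\tau\ }H_i(B;\widehat V)\longrightarrow H_i(G;\widehat V)\longrightarrow H_{i-1}(B;\widehat V)\xrightarrow{\ 1-\tau\ }\cdots,
\]
where $\tau$ is induced by $\theta$ and by $v\mapsto vt$. Because $B$ is of type $\FP$, its homology commutes with products as well as with directed unions, so
\[
H_i(B;\widehat V)=\bigcup_{j\in\ZZ}\ \prod_{k\ge j}H_i(B;V_k).
\]
The map $\tau$ acts on each factor separately and raises the degree $k$ by one. Hence $1-\tau$ is invertible, with inverse $\sum_{l\ge0}\tau^l$. It follows that $H_*(G;\widehat V)=0$, which proves the claim.

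The claim says that the augmentation ideal of $\ZZ B$ is flat. It is also finitely presented, and hence projective. So $B$ has cohomological dimension at most one, and it is free by Stallings's theorem~\cite{stallings}.
\end{proof}

\subsection{The marked polytope}

\begin{proof}[Proof of Theorem~\ref{thm:friedl}]
Let $X$ be the complex of a presentation of $G$ with $n$ generators and $n-1$ relations, so that $\chi(X)=0$. If $\Sigma(G)$ is empty, any integral polytope with no marked vertices has the required property.

Suppose that $\Sigma(G)$ is nonempty. By Proposition~\ref{prop:bns}, it contains an epimorphism onto $\ZZ$, and $G$ is an ascending HNN extension whose base $B$ is generated by finitely many elements, say $r$. Let $\phi$ be the associated character.

The kernel of $\phi$ is the increasing union of the groups $t^jBt^{-j}$. Hence, for each $k\ge1$, the subgroup $\phi^{-1}(k\ZZ)$ has index $k$ and is generated by $B$ and $t^k$. Multiplicativity of $L^2$-Betti numbers gives
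\[
k\cdot b_1^{(2)}(G)=b_1^{(2)}\bigl(\phi^{-1}(k\ZZ)\bigr)\le r+1.
\]
Letting $k\to\infty$, we find $b_1^{(2)}(\til X)=b_1^{(2)}(G)=0$. As $G$ is infinite, we also have $b_0^{(2)}(\til X)=0$, and therefore
\[
b_2^{(2)}(\til X)=\chi(X)=0.
\]
The same formula shows that every finite presentation complex of $G$ has nonnegative Euler characteristic, so the deficiency of $G$ is exactly one.

By Theorem~\ref{thm:main}, $\ZZ G$ embeds in a skew field. Theorem~\ref{thm:kielak} now shows that $\Sigma(G)$ is determined by a marked polytope. Finally, $B$ is free by Proposition~\ref{prop:free}.
\end{proof}

\section{Coherence and nonpositive curvature}\label{sec:coherence}

It remains to pass from type $\FP_2$ to finite presentability. A \emph{compact nonpositively curved $2$-complex} is a finite complex of convex Euclidean or hyperbolic polygons, glued by isometries, in which no vertex link contains an embedded cycle of length less than $2\pi$. After subdivision we may assume that it is simplicial. Its universal cover is a proper $\mathrm{CAT}(0)$ space~\cite[Chapter~II.5]{bh}.

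\begin{lemma}\label{lemma:morse}
Let $Z$ be the universal cover of a compact nonpositively curved simplicial $2$-complex. Then every connected subcomplex $L\subseteq Z$ has free fundamental group.
\end{lemma}
\begin{proof}
Fix a vertex $o$. Since $Z$ is proper, we can enumerate its vertices as $v_0=o,v_1,v_2,\dots$ in such a way that $d(o,v_i)$ is nondecreasing. Let $\Lambda_i$ be the subgraph of the link of $v_i$ spanned by the vertices $v_j$ with $j<i$.

We claim that $\Lambda_i$ is a forest. Let $i\ge1$, write $v=v_i$, and let $p$ be a point of $\Lambda_i\subseteq Z$. Straight segments in simplices are local geodesics, and hence geodesics. Since $d(o,-)$ is convex, we get $d(o,p)\le d(o,v)$. The $\mathrm{CAT}(0)$ law of cosines gives
\[
d(o,p)^2\ge d(o,v)^2+d(v,p)^2-2\,d(o,v)\,d(v,p)\cos\angle_v(o,p),
\]
and so $\angle_v(o,p)<\pi/2$. Thus $\Lambda_i$ lies in the open ball of radius $\pi/2$ about the direction of $o$, in the metric link of $v$. In a metric graph with no embedded cycle of length less than $2\pi$, such a ball is a tree. This proves the claim.

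Let $L_i$ consist of the simplices of $L$ all of whose vertices are among $v_0,\dots,v_i$. If $v_i\notin L$, then $L_i=L_{i-1}$. Otherwise, $L_i$ is obtained from $L_{i-1}$ by attaching a cone with apex $v_i$ over a subgraph of $\Lambda_i$, which is a finite, possibly empty, forest. Choose a root in each component of this forest, and let $E_i$ be the union of $v_i$ with the edges joining it to the roots.

If $w$ is a leaf of the forest other than a root, then the edge $[v_i,w]$ lies in exactly one triangle of $L_i$. Removing such leaves one at a time, we collapse $L_i$ onto $L_{i-1}\cup E_i$ without deleting any vertex.

Let $\Gamma$ be the union of all the graphs $E_i$. By induction, $L_i$ collapses onto $\Gamma\cap L_i$ for every $i$. The inclusion $\Gamma\subseteq L$ is therefore a weak homotopy equivalence, and $\pi_1(L)$ is free.
\end{proof}

\begin{prop}\label{prop:fp2}
Let $X$ be a compact nonpositively curved $2$-complex. Then every subgroup $H\le\pi_1(X)$ of type $\FP_2$ is finitely presented.
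\end{prop}
\begin{proof}
Write $H=F/R$ with $F$ free of finite rank. Since $H$ is of type $\FP_2$, the relation module $R/[R,R]$ is generated by the images of finitely many elements of $R$. Let $R_0$ be their normal closure in $F$. Then $H'=F/R_0$ is finitely presented, and the kernel $R/R_0$ of the projection $q\colon H'\surj H$ is perfect.

Let $Z=\til X$ and $Y=H\backslash Z$. Realize $q$ by a map from a finite presentation complex of $H'$ to $Y$. Its image lies in a finite connected subcomplex $K\subseteq Y$, so $q$ factors as
\[
H'\xrightarrow{\ \alpha\ }\pi_1(K)\xrightarrow{\ \beta\ }H.
\]
In particular, $\beta$ is onto. The preimage $L\subseteq Z$ of $K$ is then connected, and $\ker\beta=\pi_1(L)$ is free by Lemma~\ref{lemma:morse}.

Now $\alpha(\ker q)$ is a perfect subgroup of the free group $\ker\beta$, and hence is trivial. So $\alpha$ descends to a homomorphism $s\colon H\to\pi_1(K)$ with $\beta\circ s=\mathrm{id}$. It follows that $\ker\beta$ is the normal closure of the elements $g\cdot s(\beta(g))^{-1}$, where $g$ ranges over a finite generating set of $\pi_1(K)$. As $\pi_1(K)$ is finitely presented, so is $H$.
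\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wise}]
The first assertion is Proposition~\ref{prop:fp}. Together with Proposition~\ref{prop:fp2}, it gives coherence when $X$ is compact and nonpositively curved.

Suppose instead that $\pi_1(X)$ is hyperbolic. It has cohomological dimension at most two by Lemma~\ref{lemma:covers}. Gersten~\cite{gersten} proved that the subgroups of type $\FP_2$ of such a group are hyperbolic, and in particular finitely presented.
\end{proof}

A $2$-complex $X$ has \emph{nonpositive immersions} if every finite connected complex that immerses in $X$ either is contractible or has nonpositive Euler characteristic. Wise conjectured that this condition also implies coherence~\cite{wise-npi}. Jaikin-Zapirain and Linton~\cite{jzl} proved that it forces every finitely generated subgroup of $\pi_1(X)$ to be of type $\FP_2$. Proposition~\ref{prop:fp2} therefore yields:

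\begin{cor}\label{cor:npi}
A compact nonpositively curved $2$-complex with nonpositive immersions has coherent fundamental group.
\end{cor}

\begin{remark}\label{rem:gap}
The proof of Proposition~\ref{prop:fp2} uses curvature only to exclude nontrivial perfect subgroups of $\pi_1(L)$. This cannot be done for all subcomplexes of contractible $2$-complexes. Indeed, take the complex of a Wirtinger presentation of deficiency one for a nontrivial knot with Alexander polynomial $1$. Its fundamental group has perfect commutator subgroup, and the complex becomes contractible after attaching a disc along a meridian. A proof of Conjecture~\ref{conj:wise} along these lines would have to use the cocompact action of $H$ on $L$ as well.
\end{remark}

\begin{remark}
The tower in Lemma~\ref{lemma:tower} needs an actual $2$-complex. We do not know whether Theorem~\ref{thm:main} holds for groups of \emph{cohomological} dimension two. By that theorem, a group of cohomological dimension two that has vanishing second $L^2$-Betti number and is not locally indicable would have geometric dimension three.
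\end{remark}

\end{document}
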